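\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Or}{O}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Automorphisms and forms of surfaces over finite fields]
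{A surface over a finite field has finitely many forms and a finitely presented group of components of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every normal projective surface over $\Fbar$, the component group of the automorphism group is finitely presented, and that every normal projective surface over a finite field has only finitely many forms. The corresponding statements over $\C$ and over $\R$ are false. The proof rests on a cone theorem, of the kind conjectured by Morrison and Kawamata for Calabi--Yau varieties, which over $\Fbar$ holds for all smooth projective surfaces. It follows also that such a surface has only finitely many $(-1)$-curves up to automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The automorphisms of a projective curve form an algebraic group, with finitely many components. For a projective variety $Y$ of higher dimension, the component group
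\[
\pi_0\Aut(Y):=\Aut(Y)/\Aut^0(Y)
\]
can be infinite: it contains $\GL_2(\Z)$ when $Y$ is the square of an elliptic curve. Mazur \cite{Mazur}, in his study of the forms of a variety, asked whether it is at least finitely generated.

In general it is not. Lesieutre \cite{Lesieutre} found a counterexample of dimension six, and Dinh and Oguiso \cite{DO} found a smooth complex surface; both have infinitely many real forms. Even a smooth rational surface can have infinitely many real forms \cite{DOY}. Oguiso \cite{Oguiso} then constructed a smooth surface with discrete, non-finitely generated automorphism group over every algebraically closed field of odd characteristic, with the single exception of $\Fbar$. He showed that over $\Fbar$, for $p$ odd, no surface birational to a K3 surface can be such an example.

This leaves open whether some other surface over $\Fbar$ is a counterexample. The natural candidates are rational surfaces, which over $\Fbar$ can have infinite discrete automorphism groups without carrying any anti-pluricanonical curve \cite{Harbourne87}. We answer the question for all normal surfaces and all primes $p$.

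\begin{theorem}\label{main}
Let $Y$ be a normal projective surface over $\Fbar$. Then $\pi_0\Aut(Y)$ is finitely presented, and has only finitely many conjugacy classes of finite subgroups.
\end{theorem}

\noindent
With Oguiso's examples, this shows that $\Fbar$ is the one algebraically closed field of odd characteristic $p$ over which Mazur's question has a positive answer for surfaces.

The problem of forms has the same outcome. Surfaces will always be geometrically integral. A \emph{form} of a surface $Y_0$ over $\F_q$ is a surface over $\F_q$ that becomes isomorphic to $Y_0$ over $\overline{\F}_q$.

\begin{theorem}\label{forms}
A normal projective surface over a finite field has only finitely many forms, up to isomorphism.
\end{theorem}

Both theorems come from a statement about nef classes. For a projective surface $X$, write $N(X)$ for the lattice of line bundles modulo numerical equivalence, and $\Aut^*(X)$ for the image of $\Aut(X)$ in $\GL(N(X))$.

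\begin{definition}
If $X$ is a smooth projective surface, then $\cN(X)\subset N(X)_\R$ is the convex cone generated by the nef classes $L\in N(X)$ with $K_X\cdot L\leq 0$.
\end{definition}

\noindent
When $-K_X$ is pseudo-effective, the inequality holds for every nef class.

\begin{theorem}\label{cone}
Let $X$ be a smooth projective surface over $\Fbar$. Then:
\begin{enumerate}
\item[$(a)$] there is a rational polyhedral cone $\Pi$ such that $\Aut^*(X)\cdot\Pi=\cN(X)$;
\item[$(b)$] the group $\Aut^*(X)$ has finite index in the group of all isometries of $N(X)$ that fix $K_X$ and preserve the ample cone.
\end{enumerate}
\end{theorem}

\noindent
Both parts fail over $\C$; see \S\ref{example}.

Statements like Theorem~\ref{cone}(a) are known under Calabi--Yau hypotheses. They were proved for complex K3 surfaces by Sterk \cite{Sterk} and for complex klt Calabi--Yau surface pairs by Totaro \cite{Totaro}. In odd characteristic, they were proved for K3 surfaces by Lieblich and Maulik \cite{LM} and for Enriques surfaces by Wang \cite{Wang}; see also \cite{LMS} for finiteness results on K3 surfaces over finite fields. In these works the automorphisms come from Torelli theorems or from Mordell--Weil groups. Ours come from the pigeonhole principle, which is why no hypothesis on $K_X$ or on $p$ is needed. One further consequence is the following.

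\begin{theorem}\label{curves}
A smooth projective surface $X$ over $\Fbar$ has only finitely many $(-1)$-curves up to the action of $\Aut(X)$.
\end{theorem}

\noindent
In particular, if $X$ has infinitely many $(-1)$-curves, then $\pi_0\Aut(X)$ is infinite.

Our results concern surfaces only. We do not know whether Theorems~\ref{main} and~\ref{forms} hold in dimension three or more.

\subsection*{Methods}
A projective space over a finite field contains only finitely many surfaces of a given degree. So if a surface over a finite field has infinitely many embeddings of the same degree, then many of them have the same image, and any two with the same image differ by an automorphism. This gives Theorem~\ref{cone}(b).

That alone says nothing about finite generation, since we have little control of the ample cone. Indeed, on a rational surface in characteristic $p$ the self-intersections of curves need not be bounded below \cite{CvD}. To prove Theorem~\ref{cone}(a), we cover $\cN(X)$ by rational polyhedral cones in such a way that:
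\begin{itemize}
\item[(i)] the cones have finitely many shapes, up to isometries of $N(X)$ fixing $K_X$; and
\item[(ii)] each cone comes with an ample class, whose position relative to the cone depends only on its shape.
\end{itemize}
The ample classes in (ii) then have bounded degree, and so the cones fall into finitely many orbits.

When $K_X$ is numerically trivial, reduction theory provides the covering. When $X$ is rational, we use Cremona reduction, as in Nagata \cite{Nagata} and Harbourne \cite{Harbourne85}. In the presence of infinitely near points, the quadratic transformation called for by this procedure may not exist. Following Rains \cite{Rains}, we avoid the difficulty by blowing down to Hirzebruch surfaces in place of the plane. For (ii) we must then bound the Hirzebruch surfaces that are met along the way.

We pass from cones to groups by the theory of Looijenga \cite{Looijenga}, as Cattaneo and Fu \cite{CF} do for real forms of hyperk\"ahler manifolds. For singular surfaces we need, in addition, a lemma on the stabilizer of a vector.

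\smallskip
Section~\ref{sec:torelli} contains the counting argument and the proof of Theorem~\ref{cone}(b). Groups acting on cones are treated in \S\ref{sec:groups}, and rational surfaces in \S\ref{sec:markings}. We prove Theorem~\ref{cone}(a) in \S\ref{sec:cone}, and deduce Theorems~\ref{main}, \ref{forms} and~\ref{curves} in \S\ref{sec:main} and \S\ref{sec:final}.

\section{The isometries of the N\'eron--Severi lattice that come from automorphisms}\label{sec:torelli}

Let $N$ be a \emph{hyperbolic lattice}, i.e., an integral lattice of signature $(1,n)$ with $n\geq0$, and let $\cP$ be one of the two components of $\{x\in N_\R: x^2>0\}$. If $X$ is a smooth projective surface, then $N(X)$ is hyperbolic by the Hodge index theorem, and we take $\cP$ to contain the ample cone $\Amp(X)$. We write $\Nef(X)$ for the closure of $\Amp(X)$.

For $x\in\cP$ the space $x^\perp$ is negative definite. Hence only finitely many $v\in N$ have $|v^2|$ and $|v\cdot x|$ below a given bound, and the stabilizer of $x$ in $\Or(N)$ is finite. We use these facts without comment.

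We need the following boundedness theorem, which holds in every characteristic.

\begin{theorem}[Matsusaka--Mumford \cite{MM}; see also \cite{Kollar}]\label{mm}
Fix an algebraically closed field and a polynomial $P$. There is an integer $m\geq1$ such that $L^{\otimes m}$ is very ample whenever $L$ is an ample line bundle on a smooth projective surface with $\chi(L^{\otimes j})=P(j)$ for all $j$.
\end{theorem}

We also use that $\PP^r$ contains only finitely many reduced closed subschemes of given pure dimension and degree that are defined over $\F_q$. Indeed, each is determined by its Chow form, which has bounded degree and may be taken to have coefficients in $\F_q$.

\subsection{Isometries that make a given class ample}

Let $X$ be a smooth projective surface over $\Fbar$. Call a model $X_0$ of $X$ over a finite field \emph{split} if every class in $N(X)$ is represented by a line bundle on $X_0$. As $N(X)$ is finitely generated, any model becomes split after a finite extension of its ground field.

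\begin{proposition}\label{cosets}
Let $X_0$ be a split model of $X$, and let $\Gamma_0\subset\Aut^*(X)$ be the image of $\Aut(X_0)$. For every $A\in N(X)$, the set
\[
S_A:=\{g\in\Or(N(X)) : gK_X=K_X \text{ and } gA \text{ is ample}\}
\]
is a finite union of cosets $\Gamma_0\,g$.
\end{proposition}

\begin{proof}
The set $S_A$ is stable under left multiplication by $\Gamma_0$. We may assume that it is nonempty, so that $A^2>0$. For $g\in S_A$, choose a line bundle $L_g$ on $X_0$ with class $gA$. Since $(gA)^2=A^2$ and $K_X\cdot gA=K_X\cdot A$, Riemann--Roch shows that all the $L_g$ have the same Hilbert polynomial. By Theorem~\ref{mm}, there is one $m$ for which all the $L_g^{\otimes m}$ are very ample.

A basis of sections of $L_g^{\otimes m}$ embeds $X_0$ as a nondegenerate surface of degree $m^2A^2$ in some $\PP^r$, and then $r\leq m^2A^2+1$. Only finitely many images can occur, since the ground field is finite. If $g$ and $g'$ give the same image, then the two embeddings differ by an automorphism of $X_0$, which carries $m\,gA$ to $m\,g'A$. Thus the classes $gA$ lie in finitely many $\Gamma_0$-orbits. The stabilizer of $A$ in $\Or(N(X))$ is finite, so the proposition follows.
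\end{proof}

If $A$ is ample, then $S_A$ contains every isometry that fixes $K_X$ and preserves $\Amp(X)$. This proves Theorem~\ref{cone}(b). It also shows that $\Gamma_0$ has finite index in $\Aut^*(X)$.

\subsection{A complex surface for which Theorems~\ref{cone} and~\ref{curves} fail}\label{example}

Let $X$ be the blow-up of $\PP^2_\C$ at nine very general points. Then $\Aut(X)$ is trivial, while $X$ has infinitely many $(-1)$-curves, permuted by an infinite Weyl group that fixes $K_X$ and preserves $\Amp(X)$; see \cite{Nagata,Totaro}. Each $(-1)$-curve cuts out a facet of $\cN(X)$, so this cone is not polyhedral. Over $\Fbar$, by contrast, Theorem~\ref{curves} says that the nine points cannot be chosen so as to give infinitely many $(-1)$-curves and only finitely many automorphisms.

\section{Surfaces over finite fields have finitely presented component groups and finitely many forms}

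\subsection{Groups of polyhedral type and their stabilizers}\label{sec:groups}

Say that a group has \emph{property} (F) if it is finitely presented and has finitely many conjugacy classes of finite subgroups. This property passes to subgroups of finite index. If $\Gamma\to\Gamma'$ is surjective with finite kernel, then $\Gamma$ has (F) if and only if $\Gamma'$ does. Finitely generated virtually abelian groups have (F).

Let $N$ be a hyperbolic lattice.

\begin{lemma}\label{elementary}
A subgroup of $\Or(N)$ that fixes a nonzero $v\in N$ with $v^2\geq0$ has property~$(\mathrm F)$.
\end{lemma}

\begin{proof}
If $v^2>0$, the group is finite. If $v^2=0$, take $v$ primitive. The group acts on the negative definite lattice $M=(v^\perp\cap N)/\Z v$ through a finite quotient. The kernel of this action embeds in $\operatorname{Hom}(M,\Z v)$ by $g\mapsto g-1$.
\end{proof}

For a nonempty open convex cone $C\subset\cP$, let $C^+$ be the convex cone generated by the rational points of the closure $\overline C$.

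\begin{definition}
A subgroup $\Gamma\subset\Or(N)$ preserving $C$ is \emph{of polyhedral type on $C$} if there is a rational polyhedral cone $\Pi\subset C^+$ with $\Gamma\cdot\Pi\supset C$.
\end{definition}

\noindent
It is equivalent to ask for finitely many such cones whose translates together cover $C$, since we may pass to the cone that they generate. In particular, the condition passes to subgroups of finite index.

The following results are in \cite[Thm.~3.8, Prop.~4.1, Cor.~4.15]{Looijenga}, apart from (c), which is classical reduction theory \cite[Ch.~II]{AMRT}.

\begin{theorem}\label{looijenga}
Let $\Gamma\subset\Or(N)$ preserve $C$.
\begin{enumerate}
\item[$(a)$] If $\Pi_1,\Pi_2\subset C^+$ are rational polyhedral cones, then only finitely many $\gamma\in\Gamma$ satisfy $\gamma\Pi_1\cap\Pi_2\cap C\neq\emptyset$. In particular, the translates of $\Pi_1$ are locally finite in $C$.
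\item[$(b)$] If $\Gamma$ is of polyhedral type on $C$, then $\Gamma$ is finitely presented, and $\Gamma\cdot\Pi=C^+$ for some rational polyhedral cone $\Pi$.
\item[$(c)$] The group $\Or^+(N)$ of isometries preserving $\cP$ is of polyhedral type on $\cP$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{polyF}
A group of polyhedral type has property $(\mathrm F)$.
\end{corollary}

\begin{proof}
A finite subgroup fixes a point of $C$, by averaging. After conjugation this point lies in $\Pi$. The subgroup is then contained in the set of $\gamma$ with $\gamma\Pi\cap\Pi\cap C\neq\emptyset$, which is finite.
\end{proof}

\begin{lemma}\label{walls}
Let $\Pi\subset\overline\cP$ be a rational polyhedral cone and let $d<0$. Only finitely many $v\in N$ with $v^2=d$ are orthogonal to a point of $\Pi\cap\cP$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_r\in N$ be nonzero generators of $\Pi$. Suppose that $v$ is orthogonal to $\sum_{i\in I}a_ix_i\in\cP$, where all $a_i>0$. If $v\cdot x_i=0$ for all $i\in I$, then $v$ is orthogonal to $\sum_{i\in I}x_i\in\cP$, which leaves finitely many possibilities.

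Otherwise there are $i$ and $j$ for which $a=v\cdot x_i$ and $b=-v\cdot x_j$ are positive integers. Then $x_i$ and $x_j$ are not proportional, so $x_i\cdot x_j>0$ and $\delta:=(x_i\cdot x_j)^2-x_i^2x_j^2>0$. Let $v'$ be the orthogonal projection of $v$ to the plane that they span. The complement of this plane is negative definite, so
\[
d\leq (v')^2=-\frac{a^2x_j^2+2ab\,(x_i\cdot x_j)+b^2x_i^2}{\delta}.
\]
This bounds $ab$, and hence $a$ and $b$. Thus $v$ has bounded product with $x_i+x_j\in\cP$, and again there are finitely many possibilities.
\end{proof}

\begin{proposition}\label{stabilizer}
If $\Gamma\subset\Or(N)$ is of polyhedral type on $C$, then the stabilizer $\Gamma_v$ of any $v\in N$ has property $(\mathrm F)$.
\end{proposition}

\begin{proof}
By Corollary~\ref{polyF} and Lemma~\ref{elementary}, we may assume that $v^2<0$. We show that $\Gamma_v$ is of polyhedral type on a suitable cone. Choose a rational polyhedral cone $\Pi\subset C^+$, of full dimension, with $\Gamma\cdot\Pi\supset C$.

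Suppose first that $C':=C\cap v^\perp$ is nonempty. By Lemma~\ref{walls}, only finitely many vectors $\gamma_1v,\dots,\gamma_sv$ of the orbit $\Gamma v$ are orthogonal to a point of $\Pi\cap\cP$. Given $x\in C'$, choose $\gamma\in\Gamma$ with $\gamma x\in\Pi$. Then $\gamma v=\gamma_iv$ for some $i$, and $\gamma_i^{-1}\gamma\in\Gamma_v$ moves $x$ into $\gamma_i^{-1}\Pi\cap v^\perp$. These $s$ cones are rational polyhedral and lie in $\overline C\cap v^\perp=\overline{C'}$. So $\Gamma_v$, which acts faithfully on the hyperbolic lattice $v^\perp\cap N$, is of polyhedral type on $C'$.

Otherwise, after changing the sign of $v$, every $w\in\Gamma v$ is positive on $C$. Let $x_1,\dots,x_r\in N$ generate $\Pi$. Each $w\in\Gamma v$ is determined by the vector $(w\cdot x_j)_j\in\Z_{\geq0}^r$. By Dickson's lemma, finitely many of these vectors are minimal for the componentwise order; let $w_i=\gamma_iv$, for $1\leq i\leq s$, be the corresponding elements. For each $x\in\Pi$, the minimum of $w\cdot x$ over $\Gamma v$ is then attained at some $w_i$. Put
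\[
\Pi_i=\{x\in\Pi: w_i\cdot x\leq w_j\cdot x\text{ for all }j\},\qquad
D=\{x\in\overline C: v\cdot x\leq w\cdot x\text{ for all }w\in\Gamma v\}.
\]
The cone $D$ is closed, convex and $\Gamma_v$-stable, and contains each $\gamma_i^{-1}\Pi_i$. Since the $\Pi_i$ cover $\Pi$, the interior $C'$ of $D$ is nonempty, and it lies in $C$. At a point $x\in C'$, the vector $v$ is the unique minimizer of $w\cdot x$. So if $\gamma x\in\Pi$, then $\gamma v=w_i$ and $\gamma x\in\Pi_i$ for some $i$. Thus $\gamma_i^{-1}\gamma\in\Gamma_v$ moves $x$ into $\gamma_i^{-1}\Pi_i$, and $\Gamma_v$ is of polyhedral type on~$C'$.
\end{proof}

\subsection{Markings of rational surfaces}\label{sec:markings}

In this subsection the ground field is any algebraically closed field. Let $X$ be a smooth projective rational surface of Picard number $n+1\geq3$.

Write $\Sigma_t$ for the Hirzebruch surface with fibre class $f$ and a section $\sigma$ of square $-t$. If $t$ is odd, then $e_1:=\sigma+\frac{t-1}{2}f$ is the unique class with $e_1\cdot f=1$ and $e_1^2=-1$. We put $h:=f+e_1$.

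\begin{definition}
Consider a sequence
\[
X=X_n\to X_{n-1}\to\cdots\to X_1=\Sigma_t,
\]
where $t$ is odd and $X_i\to X_{i-1}$ is the blow-up of a point $p_i$. For $i\geq2$, let $e_i$ be the class of its exceptional curve. The pullbacks of $h,e_1,\dots,e_n$ form a basis of $N(X)$, which we call a \emph{marking} of $X$ of \emph{index} $t$.
\end{definition}

Markings exist. Indeed, $X$ blows down to a Hirzebruch surface, and the parity of $t$ can be changed by an elementary transformation, that is, by contracting on $X_2$ the curve of class $f-e_2$ in place of the curve of class $e_2$. Every marking is an orthogonal basis, with
\begin{equation}\label{gram}
h^2=1,\qquad e_i^2=-1,\qquad K_X=-3h+e_1+\cdots+e_n.
\end{equation}
The classes $h$, $e_i$ and $f-e_2=h-e_1-e_2$ are effective.

The \emph{simple roots} of a marking are the classes $\alpha_i=e_i-e_{i+1}$ for $1\leq i<n$, together with $\alpha_0=h-e_1-e_2-e_3$ if $n\geq3$. Each has square $-2$, and defines a reflection $x\mapsto x+(x\cdot\alpha_i)\alpha_i$. The next lemma, and the reduction procedure based on it, follow Rains \cite{Rains}; we include the proofs.

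\begin{lemma}\label{reflect}
If the simple root $\alpha_i$ is not effective, then reflection in $\alpha_i$ takes the marking to another marking. If $i\neq1$, the new marking has the same fibre class $f$. If $i=1$, it has index~$1$.
\end{lemma}

\begin{proof}
Let $i\geq2$. As $\alpha_i$ is not effective, $p_{i+1}$ is not on the exceptional curve over $p_i$. So the two blow-ups can be performed in the opposite order.

Let $i=1$. If $t\geq3$, or if $t=1$ and $p_2\in\sigma$, then some effective divisor of class $e_1$ passes through $p_2$, and $\alpha_1$ is effective. Hence $X_2$ is the blow-up of $\PP^2$ at two distinct points, and we exchange them.

Let $i=0$. The reflection fixes $f$ and $e_4,\dots,e_n$, and sends $(e_1,e_2,e_3)$ to
\[
(h-e_2-e_3,\ f-e_3,\ f-e_2).
\]
An elementary transformation replaces the pair of exceptional classes $(e_2,e_3)$ by $(f-e_2,e_3)$. As $\alpha_0=(f-e_2)-e_3$ is not effective, these two blow-ups can be exchanged, giving $(e_3,f-e_2)$. A second elementary transformation gives $(f-e_3,f-e_2)$. The lattice of the resulting Hirzebruch surface is the orthogonal complement of the exceptional classes, and is spanned by $f$ and $h-e_2-e_3$. The latter class has square $-1$ and meets $f$ once. So the new index is odd, and we have obtained the reflected basis.
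\end{proof}

Fix a marking, of index $t_0$. Let $\cM$ be the set of markings obtained from it by finite sequences of the reflections allowed in Lemma~\ref{reflect}. By \eqref{gram}, each of them is the image of the fixed marking under a unique isometry of $N(X)$, and this isometry fixes $K_X$. We thus regard $\cM$ as a subset of $\Or(N(X))$.

In terms of the fixed marking, let $Q$ be the rational polyhedral cone of real classes $dh-\sum m_ie_i$ satisfying
\begin{equation}\label{reduced}
m_1\geq\cdots\geq m_n\geq0,\qquad d\geq m_1+m_2+m_3,\qquad 3d\geq m_1+\cdots+m_n,
\end{equation}
where $m_3=0$ if $n=2$.

\begin{proposition}\label{cover}
The cone $Q$ lies in $\overline\cP$. Every nef class $L\in N(X)$ with $K_X\cdot L\leq0$ lies in $gQ$ for some $g\in\cM$.
\end{proposition}

\begin{proof}
For a class satisfying \eqref{reduced}, we have $\sum_{i\geq3}m_i^2\leq m_3(3d-m_1-m_2)$ and
\[
d(d-3m_3)\geq(m_1+m_2+m_3)(m_1+m_2-2m_3).
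\]
Therefore
\[
d^2-\sum m_i^2\ \geq\ d(d-3m_3)+m_3(m_1+m_2)-m_1^2-m_2^2\ \geq\ 2m_1m_2-2m_3^2\ \geq\ 0.
\]
Since $d\geq0$ and $h\in\cP$, this proves the first claim.

Now let $L$ be as in the statement, and write $L=dh-\sum m_ie_i$ in a marking belonging to $\cM$. Here $d\geq 0$ and $m_i\geq0$, because $h$ and $e_i$ are effective. If $L\cdot\alpha_i<0$ for some $i$, then $\alpha_i$ is not effective, as $L$ is nef, and we pass to the reflected marking. For $i=0$ this lowers $d$. For $i\geq1$ it preserves $d$ and lowers the number of pairs $j<l$ with $m_j<m_l$. The process therefore stops, at a marking with $L\cdot\alpha_i\geq0$ for all $i$. These inequalities, together with $L\cdot e_n\geq0$, $L\cdot(f-e_2)\geq0$ and $K_X\cdot L\leq0$, give \eqref{reduced}.
\end{proof}

\begin{proposition}\label{uniform}
There is a class $A\in N(X)$ such that $gA$ is ample for every $g\in\cM$.
\end{proposition}

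\begin{proof}
We first bound the index. Suppose that two markings, of indices $t$ and $t'$, have the same fibre class, and so define the same ruling of $X$. The strict transform of $\sigma\subset\Sigma_t$ is a section of this ruling, of square at most $-t$. Contracting a $(-1)$-curve in a fibre raises the square of a section by at most $1$. So the image of this section in $\Sigma_{t'}$ has square at most $-t+n-1$. Every section of $\Sigma_{t'}$ has square at least $-t'$, whence $t\leq t'+n-1$.

By Lemma~\ref{reflect}, each marking in $\cM$ shares its fibre class either with the fixed marking or with a marking of index $1$. Its index $t$ is therefore less than $b:=t_0+n$, and so $e_1+bf$ is very ample on $\Sigma_t$.

If $H$ is very ample on a smooth surface $S$, and $e$ is the exceptional class of the blow-up of a point, then $2H-e$ is very ample. Indeed, the blow-up is the closure of the graph of projection from the point, and $2H-e=H+(H-e)$ gives its Segre embedding. Applying this $n-1$ times, we see that
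\[
2^{n-1}(e_1+bf)-\sum_{i=2}^n2^{n-i}e_i
\]
is very ample for every marking in $\cM$. We take $A$ to be this class for the fixed marking.
\end{proof}

\subsection{Proof of Theorem~\ref{cone}(a)}\label{sec:cone}

We use the classification of surfaces in arbitrary characteristic \cite{Badescu}, and the following observation.

\begin{lemma}\label{slice}
Let $X$ be a smooth projective surface. If $R\subset\overline\cP$ is a rational polyhedral cone, then so is $R\cap\Nef(X)$.
\end{lemma}

\begin{proof}
Each of the finitely many generators of $R$ is pseudo-effective. By its Zariski decomposition \cite{Fujita}, it is negative on only finitely many irreducible curves. All other curves are nonnegative on $R$.
\end{proof}

\emph{Rational surfaces.}
If $X$ is $\PP^2$ or a Hirzebruch surface, then $\cN(X)$ is itself rational polyhedral. Otherwise we use the notation of \S\ref{sec:markings}. The open convex cone
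\begin{equation}\label{Cdef}
C=\{x\in\Amp(X): K_X\cdot x<0\}
\end{equation}
is nonempty, since $f$ is nef and $K_X\cdot f=-2$, and we have $C^+=\cN(X)$.

By Propositions~\ref{uniform} and~\ref{cosets}, there are $g_1,\dots,g_s\in\cM$ with $\cM\subset\bigcup_i\Aut^*(X)g_i$. Each $g_i$ preserves $\cP$, as $A$ and $g_iA$ are both ample. By Proposition~\ref{cover} and Lemma~\ref{slice}, the cones $g_iQ\cap\Nef(X)$ are rational polyhedral. They lie in $C^+$, by the last inequality in \eqref{reduced}. By Proposition~\ref{cover}, their translates under $\Aut^*(X)$ contain all rational points of $C$. These translates are closed and locally finite in $C$, so they cover $C$. Hence $\Aut^*(X)$ is of polyhedral type on $C$, and Theorem~\ref{looijenga}(b) gives the result.

\smallskip
\emph{Minimal surfaces of Kodaira dimension $0$.}
Here $K_X$ is numerically trivial, so $\cN(X)=\Amp(X)^+$. By adjunction, every irreducible curve of negative square has square $-2$.

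By Theorem~\ref{looijenga}(c), there is a rational polyhedral cone of full dimension in $\cP^+$ whose translates under $\Or^+(N(X))$ cover $\cP$. By Lemma~\ref{walls}, only finitely many hyperplanes $v^\perp$ with $v^2=-2$ meet its interior. They cut it into rational polyhedral cones $Q_1,\dots,Q_r$ of full dimension. Choose a lattice point $A_i$ in the interior of each $Q_i$.

The cones $gQ_i$, for $g\in\Or^+(N(X))$, form a locally finite covering of $\cP$, and no hyperplane $v^\perp$ with $v^2=-2$ meets the interior of any of them. Suppose that $gQ_i$ meets the open cone $\Amp(X)$. Then so does its interior, and so every $(-2)$-curve is positive on the whole interior. All other irreducible curves are positive on $\cP$. Hence $gQ_i\subset\Nef(X)$, and $gA_i$ is ample by Nakai's criterion. Proposition~\ref{cosets}, applied to each $A_i$, shows that these cones form finitely many orbits under $\Aut^*(X)$. So $\Aut^*(X)$ is of polyhedral type on $\Amp(X)$, and we conclude as before.

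\smallskip
\emph{Other surfaces of Kodaira dimension $0$.}
Let $\pi\colon X\to X'$ be the map to the minimal model. Then $K_X$ is numerically a combination of all the exceptional curves with positive coefficients. A nef class with $K_X\cdot L\leq0$ is thus orthogonal to them, and $\cN(X)=\pi^*\cN(X')$.

The map $\pi$ is the blow-up of a zero-dimensional subscheme $Z\subset X'$. Choose a split model $X'_0$ over a finite field over which $Z$ is defined. This model has only finitely many closed subschemes of the same length as $Z$. So a subgroup of finite index in $\Aut(X'_0)$ preserves $Z$, and lifts to $X$. Its image has finite index in $\Aut^*(X')$ by Proposition~\ref{cosets}, and so is of polyhedral type on $\Amp(X')$. We apply Theorem~\ref{looijenga}(b) to this image.

\smallskip
\emph{Surfaces of Kodaira dimension $1$ or $2$.}
With $\pi$ as above, $P:=\pi^*K_{X'}$ is nef and numerically nontrivial, and $K_X-P$ is effective. A nef class with $K_X\cdot L\leq0$ is therefore orthogonal to $P$. By the Hodge index theorem, $\cN(X)$ is zero or the ray spanned by $P$.

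\smallskip
\emph{Surfaces ruled over a curve of genus $g\geq1$.}
Blow $X$ down to a $\PP^1$-bundle over the curve, and let $e_1,\dots,e_n$ be the total exceptional classes. Let $f$ be the fibre class, and let $u$ be the rational class on the bundle with $u\cdot f=1$ and $u^2=0$. Then $K_X=-2u+(2g-2)f+\sum e_i$. For $L=au+bf-\sum m_ie_i$, this gives
\[
L^2=-a\,(K_X\cdot L)+(2g-2)a^2+\sum m_i(a-m_i).
\]
So the rational polyhedral cone $R$ defined by $a\geq0$, $0\leq m_i\leq a$ and $K_X\cdot L\leq0$ lies in $\overline\cP$. As $f$, $e_i$ and $f-e_i$ are effective, $R$ contains $\cN(X)$. By Lemma~\ref{slice}, $\cN(X)=R\cap\Nef(X)$ is rational polyhedral. \qed

\subsection{Proof of Theorem~\ref{main}}\label{sec:main}

With a view to Theorem~\ref{forms}, we prove slightly more. For a smooth projective surface $X$ over $\Fbar$, let $G\subset\Or(N(X))$ be the image of the group of all automorphisms of the scheme $X$, including those that act nontrivially on $\Fbar$. It fixes $K_X$ and preserves $\Amp(X)$. By Theorem~\ref{cone}(b), it contains $\Aut^*(X)$ with finite index.

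\begin{proposition}\label{Gv}
For every $v\in N(X)$, the stabilizer $G_v$ has property $(\mathrm F)$.
\end{proposition}

\begin{proof}
If $X$ is rational, then $G$ preserves the nonempty cone \eqref{Cdef}, and is of polyhedral type on it by Theorem~\ref{cone}(a). So Proposition~\ref{stabilizer} applies.

If $X$ has Kodaira dimension $0$, then its minimal model $X'$ is unique. Hence $G$ preserves the orthogonal decomposition $N(X)=\pi^*N(X')\oplus M$, where $M$ is negative definite. The action on the first summand has finite kernel, and its image is of polyhedral type on $\Amp(X')$ by Theorem~\ref{cone}(a). Let $v'$ be the component of $v$ in that summand. Then $G_{v'}$ has (F) by Proposition~\ref{stabilizer}, and $G_v$ has finite index in $G_{v'}$ because $\Or(M)$ is finite.

In the remaining cases $G$ fixes a nonzero nef class, namely $\pi^*K_{X'}$ or the fibre class of the unique ruling. So Lemma~\ref{elementary} applies.
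\end{proof}

Now let $Y$ be a normal projective surface over $\Fbar$. Let $\mu\colon X\to Y$ be its minimal resolution, $E$ the reduced exceptional divisor, and $v\in N(X)$ the class of $E$. Automorphisms of $Y$ lift to $X$. Conversely, as $Y$ is normal, automorphisms of $X$ that preserve $E$ descend to $Y$.

An effective divisor of class $v$ is orthogonal to the pullback of an ample class on $Y$, and so is supported on $E$. It then equals $E$, since the intersection matrix of the components of $E$ is negative definite. Thus $\Aut(Y)$ is the stabilizer of $v$ in $\Aut(X)$. Its image
\[
\Gamma:=\Aut^*(X)\cap G_v
\]
has finite index in $G_v$, and so has (F) by Proposition~\ref{Gv}.

Restriction to $\mu^*N(Y)$ gives a surjection $\Gamma\to\Aut^*(Y)$. Its kernel fixes a class of positive square, and so is finite. The surjection $\pi_0\Aut(Y)\to\Aut^*(Y)$ also has finite kernel, because the graphs of the automorphisms fixing an ample numerical class form a bounded family (see \cite{Brion}). Hence $\pi_0\Aut(Y)$ has (F). \qed

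\subsection{Proofs of Theorems~\ref{forms} and~\ref{curves}}\label{sec:final}

Let $Y_0$ be a normal projective surface over $\F_q$, and let $Y$ be its base change to $\Fbar$, which is again normal. Keep the notation $X,E,v,\Gamma$ of \S\ref{sec:main}. Let $Y_1$ be a form of $Y_0$, with minimal resolution $X_1$ and reduced exceptional divisor $E_1$. Their formation commutes with extension of the perfect field $\F_q$, and the pair $(X_1,E_1)$ determines the normal surface $Y_1$. So it suffices to show that finitely many pairs occur.

An isomorphism of $Y_1$ with $Y$ over $\Fbar$ identifies $(X_1,E_1)$ with $(X,E)$ over $\Fbar$. The Frobenius element of the Galois group, acting through the model $X_1$, then gives an element $\phi\in G_v$. It has finite order, since generators of $N(X)$ are defined over a finite extension. Changing the isomorphism conjugates $\phi$ by an arbitrary element of $\Gamma$. As $G_v$ has (F) and $\Gamma$ has finite index in it, we may assume that $\phi$ belongs to a finite list, independent of $Y_1$. For each $\phi$ in the list, fix a $\phi$-invariant ample class $A_\phi\in N(X)$, for instance by summing an orbit.

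Let $c$ be the order of the torsion subgroup of $\NS(X)$. Then $c$ times any lift of $A_\phi$ to $\NS(X)$ is Galois invariant for the model $X_1$. The corresponding component of the Picard scheme of $X_1$, with its reduced structure, is a torsor under an abelian variety over $\F_q$. It has a rational point by Lang's theorem, and this point comes from a line bundle on $X_1$ because $\F_q$ has trivial Brauer group.

So $X_1$ carries an ample line bundle of class $cA_\phi$. By Theorem~\ref{mm}, a power of it, with exponent depending only on $X$ and $\phi$, is very ample. This embeds $X_1$ over $\F_q$ in a projective space of bounded dimension, with $X_1$ and $E_1$ both of bounded degree. There are only finitely many such pairs, which proves Theorem~\ref{forms}.

For Theorem~\ref{curves}, suppose first that $X$ is not rational. Then each $(-1)$-curve is exceptional over the minimal model, or else lies in a reducible fibre of the ruling; so there are finitely many. Suppose that $X$ is rational, and take $\Pi$ as in Theorem~\ref{cone}(a). Let $X\to X'$ be the contraction of a $(-1)$-curve $D$. The rational surface $X'$ has an ample class $H$ with $K_{X'}\cdot H<0$. Its pullback lies in $\cN(X)\cap\cP$ and is orthogonal to $D$. After applying an automorphism, we may therefore assume that $D$ is orthogonal to a point of $\Pi\cap\cP$. Lemma~\ref{walls} leaves finitely many possibilities for the class of $D$, and a $(-1)$-curve is determined by its class. \qed

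\begin{thebibliography}{99}

\bibitem{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, and Y.-S.~Tai. \emph{Smooth compactifications of locally symmetric varieties}. Second edition, Cambridge University Press, 2010.

\bibitem{Badescu} L.~B\u{a}descu. \emph{Algebraic surfaces}. Universitext, Springer, 2001.

\bibitem{Brion} M.~Brion. Notes on automorphism groups of projective varieties. Lecture notes, 2018.

\bibitem{CF} A.~Cattaneo and L.~Fu. Finiteness of Klein actions and real structures on compact hyperk\"ahler manifolds. \emph{Math. Ann.} 375 (2019).

\bibitem{CvD} R.~Cheng and R.~van Dobben de Bruyn. Unbounded negativity on rational surfaces in positive characteristic. \emph{J. Reine Angew. Math.} 783 (2022).

\bibitem{DO} T.-C.~Dinh and K.~Oguiso. A surface with discrete and nonfinitely generated automorphism group. \emph{Duke Math. J.} 168 (2019).

\bibitem{DOY} T.-C.~Dinh, K.~Oguiso, and X.~Yu. Smooth complex projective rational surfaces with infinitely many real forms. \emph{J. Reine Angew. Math.} 794 (2023).

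\bibitem{Fujita} T.~Fujita. On Zariski problem. \emph{Proc. Japan Acad. Ser. A} 55 (1979).

\bibitem{Harbourne85} B.~Harbourne. Blowings-up of $\PP^2$ and their blowings-down. \emph{Duke Math. J.} 52 (1985).

\bibitem{Harbourne87} B.~Harbourne. Rational surfaces with infinite automorphism group and no antipluricanonical curve. \emph{Proc. Amer. Math. Soc.} 99 (1987).

\bibitem{Kollar} J.~Koll\'ar. Toward moduli of singular varieties. \emph{Compositio Math.} 56 (1985).

\bibitem{Lesieutre} J.~Lesieutre. A projective variety with discrete, non-finitely generated automorphism group. \emph{Invent. Math.} 212 (2018).

\bibitem{LM} M.~Lieblich and D.~Maulik. A note on the cone conjecture for K3 surfaces in positive characteristic. \emph{Math. Res. Lett.} 25 (2018).

\bibitem{LMS} M.~Lieblich, D.~Maulik, and A.~Snowden. Finiteness of K3 surfaces and the Tate conjecture. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

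\bibitem{Looijenga} E.~Looijenga. Discrete automorphism groups of convex cones of finite type. \emph{Compos. Math.} 150 (2014).

\bibitem{MM} T.~Matsusaka and D.~Mumford. Two fundamental theorems on deformations of polarized varieties. \emph{Amer. J. Math.} 86 (1964).

\bibitem{Mazur} B.~Mazur. On the passage from local to global in number theory. \emph{Bull. Amer. Math. Soc.} 29 (1993).

\bibitem{Nagata} M.~Nagata. On rational surfaces, II. \emph{Mem. Coll. Sci. Univ. Kyoto Ser. A Math.} 33 (1960).

\bibitem{Oguiso} K.~Oguiso. A surface in odd characteristic with discrete and non-finitely generated automorphism group. \emph{Adv. Math.} 375 (2020).

\bibitem{Rains} E.~M.~Rains. Generalized Hitchin systems on rational surfaces. arXiv:1307.4033.

\bibitem{Sterk} H.~Sterk. Finiteness results for algebraic K3 surfaces. \emph{Math. Z.} 189 (1985).

\bibitem{Totaro} B.~Totaro. The cone conjecture for Calabi--Yau pairs in dimension 2. \emph{Duke Math. J.} 154 (2010).

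\bibitem{Wang} L.~Wang. On automorphisms and the cone conjecture for Enriques surfaces in odd characteristic. \emph{Math. Res. Lett.} 28 (2021).

\end{thebibliography}

\end{document}
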